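\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Th}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{co}{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\dd}{{\rm d}}
\newcommand{\epr}{{\rm epr}}

\title{\bf Sustained Oscillations under Detailed Balance:\\
Construction, Periodic Laws and Entropy Production\\ for Lattice Ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Detailed balance excludes sustained oscillation in finite systems and in spin systems of dimension one or two. The same has been expected in every dimension. We show that this expectation is false. For all large $d$ we construct bounded, inhomogeneous, nearest-neighbour ferromagnetic couplings on $\Z^d$ for which both the Glauber dynamics and a gradient diffusion have time-periodic laws of every period. Moreover, by the choice of the initial law alone, the mean spin at the origin can be made to follow any slowly varying function for all time, up to a small fixed error. We also prove that every periodic law has infinite total entropy production rate.
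\end{abstract}

\section*{0\quad Introduction}

A chemical clock or a molecular motor runs only while it is driven. In the theory of Markov processes this principle takes the following form: if the rates obey detailed balance, then the law of the process cannot oscillate indefinitely. For general diffusions on $\R^n$, H.~Qian, M.~Qian and X.~Tang \cite{QQT} proved that time-reversibility, symmetry of the generator and vanishing entropy production are equivalent. A self-adjoint generator has real spectrum, so the principle holds in that setting.

Thermodynamics also needs the principle for infinitely many degrees of freedom. There the generator is still symmetric with respect to every Gibbs state. This gives no information, however, about laws which are singular to all Gibbs states.

Holley \cite{Ho} proved relaxation to the set of Gibbs states for translation-invariant laws of translation-invariant spin systems. Without translation invariance, Holley and Stroock \cite{HS1} showed that in dimensions one and two every stationary measure is Gibbs. Results for diffusions are in \cite{HS2,Fr,BRW}, and the question for higher dimensions is Problem IV.7.1 of Liggett \cite{Li}. Mountford \cite{Mo} excluded periodic laws in one dimension. The work closest to ours is that of Jahnel and K\"oppl \cite{JK}. They proved that reversible spin systems in dimensions one and two, translation invariant or not, have no periodic laws, and they expected the same for $d\ge3$. The rotating states of \cite{MS,JKu} occur in dynamics which violate detailed balance. For deterministic, formally gradient partial differential equations, Gallay and Slijep\v cevi\'c \cite{GS} observed that energy arriving from infinity can sustain a periodic orbit in dimension three or more.

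We study ferromagnets with formal energy
\[
 H=-\sum_{\{x,y\}}J_{xy}X_xX_y,\qquad 0\le J_{xy}\le\beta ,
\]
where the sum is over nearest-neighbour bonds of $\Z^d$. Write $h_x=\sum_yJ_{xy}X_y$ for the local field. Two dynamics are treated together.

\medskip
(I) \emph{Glauber dynamics.} The spin $X_x\in\{-1,1\}$ flips at rate $c_x=\frac12(1-X_x\tanh h_x)$.

(D) \emph{Gradient diffusion.} Here $X_x=\cos\theta_x$, $\theta_x\in\R/2\pi\Z$, and
\[
 \dd\theta_x=-\partial_xH\,\dd t+\sqrt2\,\dd B_x=-h_x\sin\theta_x\,\dd t+\sqrt2\,\dd B_x .
\]
Each defines a Feller semigroup $P_t$. Its generator $\cL$ has the (smooth) local functions as a core, and every Gibbs state is reversible \cite{Li,HS2}. Apart from the dimension, (I) satisfies all the hypotheses of \cite{JK}.

For large $d$ we construct couplings for which the mean of $X_0$ can follow an arbitrary slowly varying function forever (Theorem 1). There are periodic laws of every period, so every point of the imaginary axis is an eigenvalue of $\cL^*$ acting on finite measures (Theorem 2). This disproves the expectation of \cite{JK}. The couplings are not translation invariant, and the dimension we need is very large.

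Several ingredients are borrowed. On a tree, the Ising model can be sensitive to its boundary and still relax quickly; this fact and the cut-width bound used below are from \cite{BKMP}. The comparison with a censored dynamics is due to Peres and Winkler \cite{PW}. Lemma 5 adapts pulse-width modulation and dithering from electrical engineering.

Section 1 describes the mechanism and gives the definitions. In Section 2 we state Theorem 1, define the couplings and study one finite unit of the system. In Section 3 we join the units and construct the oscillating process. Section 4 treats its entropy production.

\section{The Thermodynamic Picture}

Apart from the two definitions, this section is informal and is not used in the proofs.

Under detailed balance the free energy of a box decreases, except for what enters through its boundary. An infinite system may therefore be driven by free energy stored far away. The difficulty is to deliver a \emph{rhythm}. A passive medium carries a signal over a long distance only if the signal is slow, whereas the origin has to move at a fixed frequency. The medium must turn slow signals into fast ones, and its timing errors must not accumulate.

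Our unit is a finite ferromagnet with many input sites and one output site. Its output quickly takes the sign of a very small field applied at the inputs. A slow field crossing zero thus produces a sharp switch at a precise time. The average output of many such units, switching at staggered times, is a weak but fast signal. It drives one unit closer to the origin. The bonds between units are so weak that the reaction on the outer units is negligible. High dimension provides room for very many units within a short distance.

\medskip\noindent
{\bf Definition 1}\ An \emph{entire solution} is a family $(\nu_t)_{t\in\R}$ of probability measures with $\nu_sP_t=\nu_{s+t}$ for all $s\in\R$, $t\ge0$. It is a \emph{periodic law} if it is periodic in $t$ and not constant.

\medskip\noindent
{\bf Definition 2}\ The entropy production rate of a stationary measure $\nu$ is $\epr(\nu)=\sum_xe_x(\nu)\in[0,\infty]$. For (I), $e_x$ is the relative entropy of $j_x=c_x\nu$ with respect to its image $j_x'$ under the flip at $x$. For (D), $e_x=\int v_x^2\,\dd\nu$, where $v_x\in L^2(\nu)$ is defined by
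\[
 \int(\partial_x\varphi-\varphi\,\partial_xH)\,\dd\nu=-\int\varphi v_x\,\dd\nu
 \qquad(\varphi\ \text{smooth and local}).
\]
If there is no such $v_x$, we put $e_x=\infty$.

\medskip
Formally $v_x=\partial_x\log\nu+\partial_xH$, so this is the definition of \cite{QQT} summed over the sites. It vanishes for Gibbs states.

\section{The Ferromagnet and Its Amplifiers}

\begin{Th}
Let $0<\varepsilon\le1/4$. There are $d_0$ and $c_0>0$ such that for every $d\ge d_0$ there are bounded nearest-neighbour couplings $J_{xy}\ge0$ on $\Z^d$ for which both {\rm(I)} and {\rm(D)} have the following property. For every $g:\R\to[-1,1]$ with Lipschitz constant at most $c_0$ there is an entire solution with
\[
 \Big|\int X_0\,\dd\nu_t-g(t)\Big|\le\varepsilon\qquad\text{for all }t\in\R .
\]
If $g$ has period $T$, the solution can be chosen with period $T$.
\end{Th}

The proof has four steps:

(i) replace many weak independent inputs by their mean (Lemma 1);

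(ii) build finite amplifiers with large gain and short relaxation time (Lemmas 2 and 3);

(iii) obtain any weak fast signal as the mean response to a random slow signal (Lemmas 4 and 5);

(iv) control the infinite cascade of amplifiers (Lemma 6).

\subsection{Weak Independent Inputs}

An \emph{external field} at $x$ is a function of time, bounded by one, which is added to $h_x$. We use three standard facts.

(F1) \emph{Monotonicity.} Systems driven by the same noise preserve the coordinatewise order of $X$, if their initial states and external fields are ordered. For (D) one folds $\theta_x$ into $[0,\pi]$. This gives a reflected diffusion with cooperative Lipschitz drift; in particular $X$ is itself Markov.

(F2) \emph{Locality.} Fix a local function $\varphi$ and a time $t$. Deleting bonds and adding external fields outside a box changes the expectation of $\varphi$ at time $t$ by an amount which tends to zero as the box grows, uniformly in the initial state and the fields.

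(F3) \emph{Girsanov's formula.} Run a finite system from one initial state with two deterministic external fields $f$ and $f'$. The relative entropy of the two path laws is at most $C\sum_x\int(f_x-f_x')^2\dd t$. Here $C$ depends only on a bound for the local fields. By Pinsker's inequality, the total variation distance $\|\cdot\|_{TV}$ is at most the square root of this quantity.

\begin{lem}
Run a finite system from a fixed state on a time interval of length $W\ge1$. Let $o,1,\dots,N$ be distinct sites, $0<J\le1$ and $|J'|\le1$. Let $\xi_1,\dots,\xi_N$ be independent $[-1,1]$-valued processes, independent of the noise. Suppose that $|\E\xi_i(t)-m(t)|\le\epsilon$, where $m$ is deterministic and $|m|\le1$.

Let $P$ be the path law with fields $J\xi_i(t)$ at the sites $i$ and $J'$ at $o$, averaged over $\xi$. Let $Q$ be the path law with field $Jm(t)$ at the sites $i$ and none at $o$. Then
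\[
 \|P-Q\|_{TV}\le C\sqrt W\,\Big(\sqrt N J\,(\epsilon+J\sqrt W)+|J'|\Big).
\]
\end{lem}

\begin{proof}
Let $P^{(i)}$ be the averaged path law with $\xi_i$ replaced by zero. The mutual information between $\xi_i$ and the path is at most the mean relative entropy of $P(\cdot\mid\xi_i)$ with respect to $P^{(i)}$. By independence, convexity of relative entropy and (F3), this is at most $CJ^2W$. Let $\hat\xi_i(t)$ be the conditional mean of $\xi_i(t)$ given the path before time $t$. Pinsker's inequality gives
\[
 \E\big(\hat\xi_i(t)-\E\xi_i(t)\big)^2\le CJ^2W .
\]
In the filtration of the path alone, the drifts or jump rates are the conditional means of the original ones (the innovation theorem \cite{LS}). For (D), the drift at $i$ is thus the one given by the field $J\hat\xi_i(t)$. For (I), the rate is the one given by this field, up to $O(J^2)$. By Girsanov's formula the relative entropy of $P$ with respect to $Q$ is at most
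\[
 C\sum_i\int\big(J^2\,\E(\hat\xi_i-m)^2+J^4\big)\dd t+CJ'^2W
 \le CW\big(NJ^2(\epsilon^2+J^2W)+J'^2\big).
\]
Now apply Pinsker's inequality again.
\end{proof}

\subsection{The Couplings}

The constants are chosen in the following order: a large absolute constant $\beta$, a large absolute integer $q\ge3$, a small $\delta\le\varepsilon/2$, a large integer $\Delta$, and a large $L_0$. The letter $c$ denotes positive absolute constants. The letter $C$ denotes constants which may depend on $\beta,q,\delta,\Delta$. The symbol $o(1)$ refers to $L_0\to\infty$ and is uniform in all other variables.

Put $\gamma=\frac12\Delta^{-1/4}$ and $L_{k+1}=L_k^{4/3}$. Define $N_k=\Delta^{n_k}$, with $n_k$ an integer, by $L_k^{14}\le N_k<\Delta L_k^{14}$. Set
\begin{equation}\label{par}
 J_k=N_k^{-1/2}L_k\le L_k^{-6},\qquad \eta_k=N_k^{-1/2}L_k^{1/2},\qquad W_k=L_k^{1/15}.
\end{equation}

We first draw the infinite rooted $\Delta$-ary tree in $\Z^{2q\Delta}$. Name the basis vectors $e_{r,l}$ and $f_{r,l}$, where $0\le r<q$ and $1\le l\le\Delta$. Place the root at the origin. If a vertex of depth $iq+r$ is at $z$, place its $l$-th child at $z+2^ie_{r,l}$. Join the two by the path whose interior is the segment
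\[
 z+f_{r,l}+se_{r,l},\qquad 0\le s\le2^i .
\]
The vertices are distinct, since the binary digits of their coordinates give their addresses. The segments contain no vertex, and they are disjoint. Indeed, the nonzero $f$-coordinate of a point on a segment determines $(r,l)$. The $e_{r',\cdot}$-coordinates with $r'\ne r$ then determine $i$. Finally $z$ is determined, because its $e_{r,\cdot}$-coordinates sum to $2^i-1$.

Add two more coordinates, the \emph{height} and the \emph{layer}. Take a vertex of depth $n_0+\dots+n_{k-1}$ and its descendants for $n_k$ generations. Place this finite tree in layer $k$, at height zero. Put $\ell_k=L_k^{1/q}$ and $w_k=\lceil\log\ell_k\rceil$. Extend each of its segments through the heights $0,\dots,w_k$ to a rectangle, called a \emph{wire}. Bonds inside a wire have coupling $\beta$. The two bonds joining its bottom corners to tree vertices have coupling $\gamma$.

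The resulting finite system is an \emph{amplifier of level $k$}. Its root is its \emph{output}, and its $N_k$ leaves are its \emph{inputs}. Each input is adjacent, in the layer direction, to the output of one amplifier of level $k+1$. This bond has coupling $J_k$. All other bonds of $\Z^{2q\Delta+2}$ have coupling zero. For $d\ge d_0=2q\Delta+3$ we put uncoupled copies of this system in all parallel translates of $\Z^{2q\Delta+2}$.

Since $\sum_{i\le k}\log L_i\le4\log L_k$, we have $n_0+\dots+n_k\le\log_2L_k$ when $\Delta$ and $L_0$ are large. So a wire of level $k$ has at most $\ell_k+1$ columns, and the amplifier has at most $L_k^{15}$ sites.

Until Section 3.3 we consider one isolated amplifier, with output $o$, and drop the index $k$. Let $\mu_h$ be its Gibbs measure with the constant field $h$ at all inputs, and put $M(h)=\mu_h(X_o)$. The function $M$ is smooth and odd. By (F1) it is nondecreasing.

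\subsection{Gain}

We use Wells' inequality \cite[Appendix]{BLP}. For an even single-spin law on $[-1,1]$ not concentrated at zero, there is $s_0\in(0,1]$ with the following property. In every finite ferromagnet with nonnegative fields, each mean spin is at least its value in the same model with spins $\pm s_0$. For (I) we have $s_0=1$.

\begin{lem}
$M(h)\ge1-\delta$ for $h\ge N^{-1/2}L^{1/10}$.
\end{lem}

\begin{proof}
1) Consider first Ising spins, with all couplings multiplied by $s_0^2$ and the field multiplied by $s_0$. The random-cluster measure of an isolated wire dominates independent percolation in which a bond is closed with probability $p=1-\tanh(s_0^2\beta)$ \cite{Gr}. If the bottom corners are not connected, a closed dual path joins the bottom side to another side. If its length is $m\le w$, it starts within distance $m$ of a corner. Fix $\beta$ so large that, for every $w\ge1$,
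\[
 \sum_{m\ge1}2m(3p)^m+(e^w+1)\sum_{m>w}(3p)^m\le\tfrac12 .
\]
Then the two corners have correlation at least $1/2$.

Summing out a wire leaves an effective bond between two tree vertices. The hyperbolic tangent of its coupling is at least $\frac12\tanh^2(s_0^2\gamma)\ge c\Delta^{-1/2}$. Suppose each child of a vertex has mean spin at least $m\geq 0$ in its own subtree. Then the vertex has, in its own subtree, mean spin at least
\[
 \tanh(c\sqrt\Delta\,m)\ge\min(\lambda m,\tfrac12),\qquad\lambda=\tfrac c2\sqrt\Delta\ge1 .
\]
For large $\Delta$ we have $\lambda^{n-1}\ge C^{-1}N^{1/2}L^{-1/20}$. The leaves have mean spin $\tanh(s_0h)$. So the children of $o$ have mean spin at least $1/2$ in their subtrees.

2) Return to the original spins and delete $o$. Its $\Delta$ neighbouring wire spins $Y_l$ become independent. By 1) and Wells' inequality, $\langle Y_l\rangle\ge c\gamma$. Relative to the free single-spin law, the law of $X_o$ under $\mu_h$ has density proportional to $Z(x)=\prod_l\langle e^{\gamma xY_l}\rangle$.

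Put $s=\gamma\sum_l\langle Y_l\rangle\ge c\sqrt\Delta$. Convexity gives $(\log Z)'\ge s$ on $[0,1]$. Taylor's formula gives
\[
 \log Z(x)-\log Z(-x)=2sx+O(\Delta\gamma^3x^3)\ge sx\qquad(0\le x\le1)
\]
for large $\Delta$; the implied constant is absolute. The free law is even and charges every neighbourhood of $1$. Hence $M(h)\ge1-\delta$ once $\Delta$ is large.
\end{proof}

\subsection{Relaxation Time}

\begin{lem}
Let the input field be a constant $h\in[-1,1]$. The laws of $X$ at time $\tau=L^{1/20}$, started from any two states, are within $1/4$ in total variation.
\end{lem}

\begin{proof}
1) \emph{One star.} A star $B$ consists of a tree vertex and its adjacent wires. Freeze the neighbouring tree vertices, and let $\mu$ be the Gibbs measure on $B$. Order the sites with the vertex first, followed by the wires one at a time, column by column. At most $b=w+\Delta+3$ bonds join an initial segment of this order to its complement in $B$.

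Let $X,X'$ be independent samples of $\mu$. Let $X^j$ agree with $X'$ on the first $j$ sites and with $X$ on the rest. Exchanging the first $j$ coordinates of $X$ and $X'$ shows that the law of $X^j$ is at most $e^{4\beta b}\mu$. The configurations $X^{j-1}$ and $X^j$ differ at only one site. Comparing the values of a function $f$ at both with its conditional mean over that site, we get
\[
 {\rm Var}_\mu f\le2|B|e^{4\beta b}\sum_{x\in B}\mu({\rm Var}_xf).
\]
The last sum is at most $C$ times the Dirichlet form. From any initial state, the law at time one has a density of $L^2(\mu)$-norm at most $e^{C|B|}$. This is clear for (I), and follows from Girsanov's formula for (D). Since $|B|\le C\ell^2$, the star is within $L^{-100}$ of equilibrium after a time
\[
 t_1=C\ell^{\,C_1}\log L ,
\]
where $C_1$ depends only on $\beta$. Fix $q\ge40C_1$.

2) \emph{Alternating updates.} Given the tree vertices of odd depth, the stars of the even vertices are independent, and conversely. Resample the even and the odd stars alternately from their conditional Gibbs measures.

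Integrating out a wire with corner spins $Y,Y'$ gives a weight $K(x,y)=\langle e^{\gamma xY+\gamma yY'}\rangle$ with $|\partial_x\partial_y\log K|\le\gamma^2$. Let $\psi$ be a $1$-Lipschitz function of a vertex spin. The derivative of its conditional mean with respect to a neighbouring vertex spin $y$ is the covariance of $\psi$ and $\partial_y\log K$. This is at most $\gamma^2$ in absolute value.

So two copies of the chain can be coupled so that the vector $D_j$ of mean absolute differences, at the vertices updated in step $j$, satisfies $D_{j+1}\le\gamma^2AD_j$. Here $A$ is the adjacency matrix of the tree. Its norm is at most $2\sqrt\Delta$, and therefore $\|D_{j+1}\|_2\le\frac12\|D_j\|_2$.

In step $j+1$ the updated stars can be made to coincide, except with probability $C\|D_j\|_1$. After one further step the whole configurations then coincide. Take $j=\lceil100\log_2L\rceil$ and start one copy from $\mu_h$. Now replace each resampling by running the dynamics for time $t_1$ with the vertices of the other parity frozen. By 1), this censored dynamics ends within $L^{-80}$ of $\mu_h$, from any initial law. Its duration is $t_2=(j+2)t_1\le\tau-1$.

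3) \emph{Removing the censoring.} We give the argument of \cite{PW} in a form which covers both dynamics. Start from a smooth increasing density $f_0$ relative to $\mu_h$. By reversibility and (F1), the density $f_s$ of the censored process remains increasing. For increasing $\varphi$,
\[
 \frac{\dd}{\dd s}\int f_s\,P_{t_2-s}\varphi\,\dd\mu_h=\sum_{x\ {\rm frozen}}\cE_x(f_s,P_{t_2-s}\varphi)\ge0 .
\]
Here $P_t$ is the semigroup of the amplifier and $\cE_x$ is the part of its Dirichlet form belonging to $x$. The sign holds because both arguments are increasing. Thus censoring raises the mean of $\varphi$.

Let $f_0$ concentrate at the state $X\equiv1$. Started there, the uncensored dynamics has $\E X_x(t_2)\le\mu_h(X_x)+2L^{-80}$ for every $x$. The analogous lower bound holds from $X\equiv-1$. By (F1), any two copies driven by the same noise satisfy
\[
 \E\sum_x|X_x(t_2)-X'_x(t_2)|\le4L^{-65}.
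\]
This proves the lemma for (I).

For (D), the folded angles satisfy $\|\theta-\theta'\|_2^2\le C\sum_x|X_x-X_x'|$. Shift a path by $(1-s)(\theta'-\theta)$, $0\le s\le1$, and apply Girsanov's formula. This shows that one unit of time later the two laws are within $C\|\theta-\theta'\|_2$ in total variation. The mean of this quantity is $o(1)$.
\end{proof}

\section{Construction of the Oscillating Markov Process}

Let $\cB(\Omega)$ be the set of continuous functions $a:\R\to[-1,1]$ whose distributional Fourier transform is supported in $[-\Omega,\Omega]$. Bernstein's inequality gives $|a'|\le\Omega$. We give $\cB(\Omega)$ the topology of locally uniform convergence, in which it is compact.

\subsection{Response to a Slow Signal}

\begin{lem}
Let $a\in\cB(1/L)$, and apply the field $\eta a(t)$ at all inputs. There is a function $\cR a$ such that, for every $t$ and every state at time $t-W$,
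\[
 |\E X_o(t)-\cR a(t)|\le L^{-5},\qquad |\cR a(t)-M(\eta a(t))|\le CL^{-2/5}.
\]
The map $\cR$ is odd and commutes with time shifts, and $\cR a(t)$ is continuous in $(a,t)$.
\end{lem}

\begin{proof}
On an interval of length at most $W$, replace the field by its value at the right endpoint. By (F3) this changes the path law by at most
\[
 C\sqrt N\,\eta\,L^{-1}W^{3/2}=CL^{-2/5}
\]
in total variation. By Lemma 3, the evolution over any interval of length $\tau$ therefore contracts total variation distances by a factor $1/2$.

Define $\cR a(t)$ as the limit of $\E X_o(t)$ when the starting time tends to $-\infty$. Since $W/\tau=L^{1/60}$, the first bound follows. The second follows by comparison with the constant field $\eta a(t)$ on $[t-W,t]$. The limit is uniform, so (F3) gives continuity. The two symmetries are inherited from the dynamics.
\end{proof}

\subsection{Fast Signals from Slow Ones}

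The error $L^{-2/5}$ in Lemma 4 is too large to pass through infinitely many levels. In the next lemma we correct for it.

\begin{lem}
For every $b\in\cB(L^{-3/4})$ there is a random $a\in\cB(1/L)$, whose law depends measurably on $b$, such that
\[
 \sup_t\big|\E\,\cR a(t)-L^{-3/8}b(t)\big|\le L^{-5}.
\]
\end{lem}

\begin{proof}
Let $\cC$ be the set of all functions $\E\,\cR a$ with $a$ random in $\cB(1/L)$. It is convex and symmetric. Using a random shift and a sign, we also see that $K*f\in\|K\|_1\,\cC$ for $f\in\cC$ and real $K\in L^1(\R)$.

1) \emph{A first approximation.} Let $b\in\cB(L^{-7/10})$. Put $\kappa=L^{-1/3}$ and $\omega=1/(2L)$. Let $\alpha$ and $u$ be independent and uniform on $[0,2\pi]$ and $[\frac14,\frac12]$. Define $t_m$ by $\omega t_m+\alpha=m\pi$, and set
\[
 a(t)=u\sin(\omega t+\alpha)+\kappa\tilde b(t),\qquad
 \tilde b(t)=\sum_{m\in\Z}b(t_m)\,S(\omega t+\alpha-m\pi),
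\]
where $S(x)=(\sin x/x)^2$. The function $S$ has spectrum in $[-2,2]$, and $\sum_mS(x-m\pi)=1$. Hence $|\tilde b|\le1$ and $a\in\cB(1/L)$.

Fix $t$ and put $Z=u\sin(\omega t+\alpha)$. Its density $p$ is a fixed bounded even function, continuous and positive at zero. If $|Z|\le2\kappa$, then $|t-t_m|\le C\kappa L$ for some $m$. In that case
\begin{equation}\label{near}
 |\tilde b(t)-b(t)|\le C\kappa L\cdot L^{-7/10}+C\kappa^2=o(1).
\end{equation}
Let $\sigma$ be the positive measure $\dd M(\eta y)$ on $[-1,1]$. Its mass is at most $2$. Since $\eta\kappa=N^{-1/2}L^{1/6}$, Lemma 2 gives $\sigma([-\kappa,\kappa])\ge2-2\delta$. As $\E M(\eta Z)=0$,
\[
 \E M(\eta a(t))=\int\Big({\mathbb P}(Z+\kappa\tilde b(t)\ge y)-{\mathbb P}(Z\ge y)\Big)\,\sigma(\dd y).
\]
The integrand is always at most $\kappa\|p\|_\infty$ in absolute value. For $|y|\le\kappa$, the two events can differ only when $|Z|\le2\kappa$. By (\ref{near}) the integrand is then $\kappa p(0)b(t)+o(\kappa)$.

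Put $\kappa'=2p(0)\kappa$ and $f=\E\,\cR a\in\cC$. Since $L^{-2/5}=o(\kappa)$, Lemma 4 gives
\begin{equation}\label{first}
 \|b-f/\kappa'\|_\infty\le\Big(1+\frac{\|p\|_\infty}{p(0)}\Big)\delta+o(1)\le\tfrac13\,2^{-120},
\end{equation}
provided $\delta$ is below an absolute constant.

2) \emph{Iteration.} Let $K_\Omega$ be the de la Vall\'ee Poussin kernel. Its Fourier transform equals one on $[-\Omega,\Omega]$ and vanishes outside $[-2\Omega,2\Omega]$. It satisfies $\|K_\Omega\|_1\le3$, and $K_\Omega*b=b$ for $b\in\cB(\Omega)$. If $b\in\cB(\Omega)$ and $\Omega\le L^{-7/10}$, convolving (\ref{first}) with $K_\Omega$ gives
\[
 b=K_\Omega*f/\kappa'+2^{-120}b_1,\qquad f\in\cC,\quad b_1\in\cB(2\Omega).
\]
Start with $\Omega=L^{-3/4}$, and apply this identity to the successive remainders, $j=\lfloor\frac1{20}\log_2L\rfloor$ times in all. The bandwidth never exceeds $L^{-7/10}$. We find that $b$ is within $2^{-120j}\le2^{120}L^{-6}$ of an element of $(6/\kappa')\,\cC$. Since $6L^{-3/8}/\kappa'\le1$, the claimed bound follows. Every step is given by an explicit Borel operation, which proves measurability.
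\end{proof}

\subsection{The Cascade}

Give the amplifier of level zero a random signal $a_0\in\cB(1/L_0)$. We assign signals to the other amplifiers recursively. Suppose the amplifier $v$ of level $k$ has the signal $a_v\in\cB(1/L_k)$. For the amplifiers $v'$ attached to its inputs, choose signals $a_{v'}$ by Lemma 5 with $b=a_v$, independently given $a_v$. This is possible because $L_{k+1}^{-3/4}=1/L_k$. We obtain
\begin{equation}\label{sig}
 \big|\E[\cR_{v'}a_{v'}(t)\mid a_v]-L_k^{-1/2}a_v(t)\big|\le L_{k+1}^{-5}.
\end{equation}
All signals are independent of the noise of the dynamics.

Fix $K$. Delete the bonds of strength $J_K$, and apply the field $\eta_Ka_v(t)$ at the inputs of each amplifier $v$ of level $K$. No other external field is applied. Start the system from $X\equiv1$ at a time $s$, and call the resulting process $X^K$.

\begin{lem}
For all $t\ge s+W_0+\dots+W_K$ we have $|\E X^K_0(t)-\E\,\cR a_0(t)|\le L_0^{-4}$.
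\end{lem}

\begin{proof}
The output of an amplifier of level $k$ feels a field of size at most $J_{k-1}$ from level $k-1$; we put $J_{-1}=0$. Define $X^\pm$ by replacing each of these fields with the constant $\pm J_{k-1}$. The fields acting on inputs are left as they are. With common noise, (F1) gives $X^-\le X^K\le X^+$. In $X^\pm$, no amplifier is influenced by the spins of a lower level.

We claim that for $v$ of level $k$, with output $o$, and for $t\ge s+W_k+\dots+W_K$,
\begin{equation}\label{ind}
 \big|\E[X^\pm_o(t)\mid a_v]-\cR_va_v(t)\big|\le L_k^{-4}.
\end{equation}
We use downward induction on $k$. Write $L=L_k$ and condition on $a_v$.

If $k<K$, let $\xi_i$ be the outputs, in $X^+$, of the amplifiers attached to $v$. They are independent of each other and of the noise in $v$. By (\ref{sig}) and the induction hypothesis, their means on $[t-W_k,t]$ are within $2L^{-16/3}$ of $m=L^{-1/2}a_v$. By (\ref{par}), $J_km=\eta_ka_v$.

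Restart $v$ from $X\equiv1$ at time $t-W_k$, with the same inputs and noise. This can only increase its output. By Lemma 1, the law of the restarted process is within
\[
 CL^{1/30}\Big(L\big(2L^{-16/3}+L^{-6+1/30}\big)+L^{-9/2}\Big)=o(L^{-4})
\]
of the law of the isolated amplifier driven by $\eta_ka_v$. Here we used $J_{k-1}\le L^{-9/2}$. If $k=K$, the input field is exactly $\eta_Ka_v$, and (F3) gives the same conclusion.

Lemma 4 now yields $\E[X_o^+(t)\mid a_v]\le\cR_va_v(t)+L^{-4}$. In the same way $\E[X_o^-(t)\mid a_v]\ge\cR_va_v(t)-L^{-4}$. Since $X^-\le X^+$, this proves (\ref{ind}). The case $k=0$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Put $c_0=L_0^{-2}$. Convolve $g$ with the probability density proportional to $S(t/(4L_0))^2$. The result $\tilde g$ belongs to $\cB(1/L_0)$, and $|\tilde g-g|\le C/L_0$. Take $a_0=(\tilde g-U)/2$, with $U$ uniform on $[-1,1]$. Then $\E\,{\rm sign}\,a_0(t)=\tilde g(t)$. By Lemma 2, $M(\eta_0a_0(t))$ is within $\delta$ of this sign, except with probability $o(1)$. Lemmas 4 and 6 give
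\[
 |\E X_0^K(t)-g(t)|\le\delta+o(1)\le\varepsilon .
\]
With $s=-K-W_0-\dots-W_K$, this holds for all $t\ge-K$.

The configuration space is compact. Choose a subsequence of $K$ along which the law at time $-n$ converges weakly, to $\nu_{-n}$ say, for every positive integer $n$. The deleted bonds and the external fields leave every finite box as $K\to\infty$. By (F2) and the Feller property, the law at any time $t\ge-n$ converges to $\nu_t=\nu_{-n}P_{t+n}$. This is the required entire solution. It evolves under the unforced dynamics.

If $g$ has period $T$, let $\nu^*$ be a limit point of $n^{-1}\sum_{j=0}^{n-1}\nu_{jT}$. Then $\nu^*P_T=\nu^*$, and $|\nu^*P_t(X_0)-g(t)|\le\varepsilon$ for all $t\ge0$. Extend $\nu^*P_t$ periodically to $t\in\R$.
\end{proof}

\subsection{Periodic Laws of Every Period}

\begin{Th}
For the couplings constructed above and every $\omega>0$, each of {\rm(I)} and {\rm(D)} has a nonzero finite complex measure $\rho$ with $\rho P_t=e^{i\omega t}\rho$. It also has a periodic law of minimal period $2\pi/\omega$.
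\end{Th}

\begin{proof}
Choose an integer $n$ with $\omega'=\omega/n\le c_0$, and put $T=2\pi/\omega'$. Apply Theorem 1 to $g(t)=\sin\omega't$. Let $\nu_t$ be the marginal of the periodic solution on the copy of $\Z^{2q\Delta+2}$ through the origin. Define
\[
 \nu'=\frac1T\int_0^T\nu_t\,\dd t,\qquad \rho'=\frac1T\int_0^Te^{-i\omega't}\nu_t\,\dd t .
\]
Then $\nu'$ is stationary, $|\rho'|\le\nu'$ and $\rho'P_t=e^{i\omega't}\rho'$. Also $|\rho'(X_0)|\ge\frac12-\varepsilon>0$.

The copies evolve independently. Let $\rho$ be the product of $\rho'$ on $n$ copies and $\nu'$ on all the others. Let $\bar\nu$ be the product of $\nu'$ on all copies. Then $\rho\ne0$, $\rho P_t=e^{i\omega t}\rho$, $\rho(1)=0$ and $|\rho|\le\bar\nu$. So $\bar\nu+{\rm Re}(e^{i\omega t}\rho)$ is an entire solution. Its integral against a real function $\varphi$ with $\rho(\varphi)\ne0$ has minimal period $2\pi/\omega$.
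\end{proof}

\section{Irreversibility and Entropy Production}

We now show that a periodic law always dissipates at an infinite total rate.

\begin{Th}
Consider {\rm(I)} or {\rm(D)} with arbitrary bounded couplings, in any dimension. Let $\bar\nu$ be the time average of a periodic law. Then $\bar\nu$ is stationary, it is not reversible, and $\epr(\bar\nu)=\infty$.
\end{Th}

\begin{proof}
Stationarity is clear. Since the law is not constant, it has a nonzero Fourier coefficient $\rho$ at some frequency $\omega\ne0$. As above, $\rho P_t=e^{i\omega t}\rho$ and $|\rho|\le\bar\nu$. Let $\psi$ be the complex conjugate of $\dd\rho/\dd\bar\nu$. Then
\[
 \int\bar\psi\,P_t\psi\,\dd\bar\nu=e^{i\omega t}\int|\psi|^2\dd\bar\nu .
\]
Since $P_t$ is a contraction of $L^2(\bar\nu)$, it follows that $P_t\psi=e^{i\omega t}\psi$. Thus the semigroup is not self-adjoint, and $\bar\nu$ is not reversible.

Suppose that $\epr(\bar\nu)<\infty$. Let $f$ and $\varphi$ be smooth local functions. For (D), Definition 2 gives
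\[
 \int\varphi\,\cL f\,\dd\bar\nu=-\sum_x\int(\varphi v_x+\partial_x\varphi)\,\partial_xf\,\dd\bar\nu .
\]
For (I), let $\nabla_x$ be the increment under the flip at $x$. Then
\[
 \int\varphi\,\cL f\,\dd\bar\nu=\frac12\sum_x\Big(\int\varphi\,\nabla_xf\,\dd(j_x-j_x')-\int\nabla_x\varphi\,\nabla_xf\,\dd j_x'\Big).
\]
The inequality $(y-z)^2/(y+z)\le\frac12(y-z)\log(y/z)$ shows that the density of $j_x-j_x'$ with respect to $j_x+j_x'$ has squared $L^2(j_x+j_x')$-norm at most $e_x$.

By stationarity, $\cE(f)=-{\rm Re}\int\bar f\cL f\,\dd\bar\nu$ equals $\sum_x\int|\partial_xf|^2\dd\bar\nu$ for (D), and $\frac12\sum_x\int|\nabla_xf|^2\dd j_x$ for (I). In both cases the Cauchy--Schwarz inequality gives
\[
 \Big|\int\varphi\,\cL f\,\dd\bar\nu\Big|\le C_\varphi\big(1+\sqrt{\epr(\bar\nu)}\big)\,\cE(f)^{1/2}.
\]
Local functions are a core for the Feller generator, hence also for the generator in $L^2(\bar\nu)$. So there are local $f_n$ with $f_n\to\psi$ and $\cL f_n\to i\omega\psi$ in $L^2(\bar\nu)$. Then $\cE(f_n)\to0$. It follows that $\omega\int\varphi\psi\,\dd\bar\nu=0$ for every local $\varphi$, which contradicts $\psi\ne0$.
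\end{proof}

\begin{co}
For $d\ge d_0$, the nearest-neighbour ferromagnets of Theorem 1 have stationary measures with infinite entropy production rate. These measures are not Gibbs states.
\end{co}

Thus, in an infinite system, reversibility and entropy production depend on the state as well as on the generator. The same generator is self-adjoint, with zero entropy production, in every Gibbs state, and sustains oscillations in other states. Two questions are not settled here. The first is the least dimension in which detailed balance allows a periodic law. The second is whether a translation-invariant interaction can have one.

\end{document}
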